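\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\wt}{\widetilde}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Level sets of the continuum GFF]{On connectivity of level sets of the continuum Gaussian Free Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how negative the circle averages $h_r(x)$ of the planar Gaussian Free Field must become along a connected set. There is a constant $a_\star\in(0,\infty)$ such that the set of~$x$ with $\liminf_{r\downarrow0}h_r(x)/\sqrt{\log\log(1/r)}\ge-a$ is totally disconnected for $a<a_\star$ and contains a continuum for $a>a_\star$. In particular, the circle averages cannot be bounded, even from one side, at all points of a curve. Total disconnectedness was previously known for thick points, where the averages grow like $\log(1/r)$. The proofs use a coupling of two free fields and a stability estimate for first passage sets.
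\end{abstract}

\maketitle

\section{Introduction and results}

The subject of this paper is the topology of the level sets of the planar Gaussian Free Field (GFF). Let $D\subset\R^2$ be non-empty, bounded and open, and let $h$ be the GFF in~$D$ with zero boundary values, that is, the standard Gaussian of $H^1_0(D)$ for the norm $\|\nabla v\|_2$. As $h$ is only a distribution, its size near a point~$x$ is measured by the average $h_r(x)$ over the circle of radius~$r$ about~$x$. We use the version that is jointly continuous in $(x,r)$.

For fixed~$x$, the process $t\mapsto h_{e^{-t}}(x)$ evolves as a Brownian motion, and so it is unbounded in both directions. Exceptional points behave differently. Sheffield~\cite[Section~2.8]{Sh} proposed to study the sets
\begin{equation}\label{e:Sh}
\Bigl\{x\in D\colon\limsup_{r\downarrow0}|h_r(x)-f(r)|\le C\Bigr\},
\end{equation}
where $f$ is a given function. For $f=0$ these are the natural candidates for level sets of~$h$. A closely related family consists of the sets of $\gamma$-thick points, defined (up to normalization) by $h_r(x)/\log(1/r)\to\gamma$. Their dimension was found by Hu, Miller and Peres~\cite{HMP}.

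Aru, Papon and Powell~\cite{APP} proved that the $\gamma$-thick points form a totally disconnected set for every $\gamma\ne0$. They used the coupling of~$h$ with the conformal loop ensemble $\mathrm{CLE}_4$, whose loops they showed to consist of $0$-thick points. For log-correlated fields in high dimensions, thick points do percolate (Ding, Gwynne and Zhuang~\cite{DGZ}).

In the plane, connectivity is thus lost somewhere in the regime $h_r(x)=o(\log(1/r))$. To our knowledge, it has remained open where this happens, and even whether the set~\eqref{e:Sh} with $f=0$ can contain a curve. The level lines of Schramm and Sheffield~\cite{SS09,SS13} make this plausible, since the field has bounded boundary values along them. We show that no such curve exists, and we identify the scale of the transition.

\subsection{Main results}

A \emph{continuum} is a compact connected set with more than one point. A set is \emph{totally disconnected} if none of its connected subsets has more than one point. For $r\le1/3$ and $a\in\R$, put
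\[
\lambda(r):=\sqrt{\log\log(1/r)},\qquad
\mathcal L_a:=\Bigl\{x\in D\colon\liminf_{r\downarrow0}\frac{h_r(x)}{\lambda(r)}\ge-a\Bigr\}.
\]

\begin{theorem}[Connectivity threshold]\label{t:main}
There is $a_\star\in(0,\infty)$, independent of~$D$, such that the following holds almost surely:
\begin{enumerate}
\item If $a<a_\star$, then $\mathcal L_a$ is totally disconnected.
\item If $a>a_\star$, then every non-empty open subset of~$D$ contains a continuum that lies in~$\mathcal L_a$.
\end{enumerate}
\end{theorem}

The first part can be applied to $h$ and $-h$ together:

\begin{corollary}\label{c:main}
Almost surely, every connected subset of~$D$ with more than one point contains a point~$x$ with
\[
\liminf_{r\downarrow0}\frac{h_r(x)}{\lambda(r)}\le-a_\star
\quad\text{and}\quad
\limsup_{r\downarrow0}\frac{h_r(x)}{\lambda(r)}\ge a_\star .
\]
In particular, the points at which $h_r(x)$ stays bounded from above or from below as $r\downarrow0$ form a totally disconnected set.
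\end{corollary}

The last set contains all $\gamma$-thick points with $\gamma\ne0$. The corollary therefore includes the main theorem of~\cite{APP}, with a proof that does not use $\mathrm{CLE}_4$. The same method decides the connectivity of all the sets~\eqref{e:Sh}:

\begin{theorem}[General centering]\label{t:f}
There is $a_0>0$ such that, for every continuous $f\colon(0,1)\to\R$, the set
\[
\Bigl\{x\in D\colon\limsup_{r\downarrow0}\frac{|h_r(x)-f(r)|}{\lambda(r)}<a_0\Bigr\}
\]
is almost surely totally disconnected.
\end{theorem}

\subsection{Remarks and open questions}

In the Brownian time $t=\log(1/r)$, the critical envelope is $a_\star\sqrt{\log t}$. This is far below the order $\sqrt{t\log\log t}$ seen at a typical point. Two matters are not resolved here.

\smallskip\noindent
\textsl{The critical constant:} We do not compute $a_\star$ or decide what happens at $a=a_\star$. One may ask for an integral test that covers general envelopes.

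\smallskip\noindent
\textsl{Two-sided bounds and curves:} The continua in Theorem~\ref{t:main}(2) come with a lower bound on the field only, and we do not show that they contain arcs. In particular, we do not prove that $\lambda$ is the optimal scale in Theorem~\ref{t:f}.

\subsection{Main ideas and outline}

The proof of $a_\star>0$ is by contradiction. Suppose that continua with bounded-below averages exist. By symmetry, so do continua with bounded-above averages. A zero-one law and planarity then force a continuum of the first kind for~$h$ to meet one of the second kind for a second field~$\wt h$, however the two fields are coupled. We build a coupling in which they cannot meet. At each scale, $h$ is obtained by lowering $\wt h$ slightly in most places. To preserve the law, we must also create and remove a few deep wells with high rims. The meeting point cannot be near a well created in~$h$, because of its depth. It cannot be inside a well removed from~$\wt h$, because the second continuum would have to cross the rim. So it only sees the lowering, which accumulates without bound. Trading rare local defects for a uniform change of a parameter is in the spirit of Aizenman and Grimmett~\cite{AG}.

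The proof of $a_\star<\infty$ starts from the first passage sets of Aru, Lupu and Sep\'ulveda~\cite{ALS1,ALS2}. We show that the places on such a set where circle averages are too negative are dominated by sparse independent obstacles. We then show that these obstacles do not destroy all continua. The reason is that they carry only a small part of the harmonic measure of a blocking cluster.

Section~\ref{s:red} derives the main results from two key propositions. Section~\ref{s:coup} proves the first one. Section~\ref{s:fps} proves the second one from two lemmas, which are established in Section~\ref{s:tech}.

\section{Reduction to two key propositions}\label{s:red}

Here we isolate the two probabilistic statements behind our results and carry out the topological part of the argument.

\subsection{Key propositions}

For a continuum $\Gamma\subset D$, let
\[
\Theta(\Gamma):=\limsup_{r\downarrow0}\max_{x\in\Gamma}\frac{-h_r(x)}{\lambda(r)},
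\qquad
\Theta_f(\Gamma):=\limsup_{r\downarrow0}\max_{x\in\Gamma}\frac{|h_r(x)-f(r)|}{\lambda(r)}.
\]
Fix one of these two functionals and a number~$a$. Call $\Gamma$ \emph{admissible} if the functional is less than~$a$ at~$\Gamma$. Subcontinua of admissible continua are admissible.

\begin{lemma}\label{l:01}
Let $H\subset D$ be compact and let $H_1,H_2\subset H$ be compact and disjoint. The probability that an admissible continuum in~$H$ meets both $H_1$ and $H_2$ is zero or one. It does not depend on $D\supset H$ and is invariant under isometries of the plane. Moreover, $\inf_\Gamma\Theta(\Gamma)$ is almost surely equal to a constant $a_\star\in[-\infty,\infty]$ that does not depend on~$D$.
\end{lemma}

\begin{proof}
For $m\ge3$, consider the random compact sets
\begin{equation}\label{e:K}
\mathcal K_{a',m}:=\bigl\{x\colon \dist(x,D^c)\ge 2/m,\ h_r(x)\ge-a'\lambda(r)\text{ for all }r\le1/m\bigr\}.
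\end{equation}
We have $\Theta(\Gamma)<a$ exactly when $\Gamma\subset\mathcal K_{a',m}$ for some~$m$ and some rational $a'<a$. This gives measurability, and $\Theta_f$ is treated in the same way.

Neither functional changes when we add to~$h$ a function that is continuous near~$\Gamma$. Expanding $h$ in a smooth orthonormal basis, we can thus apply Kolmogorov's zero-one law. For open $D'\subset D$, the restriction of $h$ to $D'$ is a GFF in~$D'$ plus a harmonic function. This gives independence of the domain, and hence invariance under isometries.

Finally, every continuum has arbitrarily small subcontinua. So $\inf_\Gamma\Theta(\Gamma)$ is the infimum of the corresponding constants for countably many discs. These constants agree by scaling, because $\lambda(cr)/\lambda(r)\to1$.
\end{proof}

From now on $a_\star$ denotes the constant of Lemma~\ref{l:01}. In both key propositions, and in Sections~\ref{s:coup}--\ref{s:tech}, we take $D:=(-2,2)^2$.

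\begin{proposition}[Separating coupling]\label{p:coup}
There is $a_0>0$ with the following property. For each $r_0\in(0,1/3)$ there is a coupling of two GFFs $h$ and $\wt h$ such that, outside an event of probability at most~$1/4$, no continuum $\Gamma\subset[-1,1]^2$ of diameter at least~$r_0$ contains a point~$x$ with
\begin{equation}\label{e:meet}
\wt h_r(y)-h_r(x)\le 2a_0\lambda(r),\qquad y\in\Gamma,\ r\le r_0 .
\end{equation}
\end{proposition}

\begin{proposition}[Existence of continua]\label{p:exist}
There is $a_1<\infty$ such that, with probability at least~$1/2$, some continuum $\Gamma\subset[-1,1]^2$ has $\Theta(\Gamma)\le a_1$.
\end{proposition}

\subsection{Proof of main results from Propositions~\ref{p:coup} and~\ref{p:exist}}

By a \emph{quad} we mean a closed square or a closed half-annulus, with its four sides. A \emph{crossing} is a continuum in the quad that meets two opposite sides. Two crossings in different directions always intersect.

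\begin{lemma}\label{l:cross}
If admissible continua exist with positive probability, then some quad in $[-1,1]^2$ almost surely has admissible crossings in both directions.
\end{lemma}

\begin{proof}
Identify $\R^2$ with $\mathbb C$. Choose $d\in(0,1/2)$ such that, with positive probability, there is an admissible~$\Gamma$ of diameter larger than~$2d$. Let $\Gamma'\subset\Gamma$ be a subcontinuum of diameter less than~$d$.

If $\Gamma'$ is convex, it contains a segment. It then contains a crossing of a small square with rational center, side and angle. If this can be arranged with positive probability, then a fixed square has an admissible crossing with positive probability. Lemma~\ref{l:01} and a rotation by $\pi/2$ give the claim.

We may therefore assume that $\Gamma'$ is not convex. Then three of its points span a triangle whose interior contains a rational point $o\notin\Gamma'$. For some rational $s>0$ we have $s<|z-o|<d$ on~$\Gamma'$. Set
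\[
H_s:=\{z\colon s\le|z|\le d,\ \operatorname{Im}z\ge0\}.
\]
Join the three points by a path in a small neighborhood of~$\Gamma'$. Along this path a continuous branch of $\arg(z-o)$ covers an interval of length at least $\pi+\eta$, where $\eta>0$ depends only on~$o$ and the three points. Hence a subpath crosses $o+e^{i\theta}H_s$ between its straight sides, with $\theta$ in a finite set of rationals that depends only on~$\eta$. Shrinking the neighborhood and taking a Hausdorff limit, we get such a crossing inside~$\Gamma'$.By countability and Lemma~\ref{l:01}, there is thus a deterministic~$s$ for which $H_s$ almost surely has an admissible crossing between its straight sides. For this~$s$, take a rational point $o'$ that lies below a lowest point of~$\Gamma$ and within distance~$s$ of it. Then $\Gamma$ lies above~$o'$ and leaves the disc of radius~$d$ about~$o'$. So it contains a crossing of $o'+H_s$ between the two circular sides. Another application of Lemma~\ref{l:01} finishes the proof.
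\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:f} and Corollary~\ref{c:main}]
Proposition~\ref{p:exist} gives $a_\star\le a_1$. Suppose that $a_\star<a_0$. Apply Lemma~\ref{l:cross} to $\Theta$ with $a=a_0$, and recall that $-\wt h$ is a GFF. If $r_0$ is small enough, every crossing of the resulting quad has diameter at least~$r_0$, and each of the following events has probability at least~$3/4$:
\begin{itemize}
\item There is a crossing $\Gamma'$ in the first direction on which $h_r\ge-a_0\lambda(r)$ for all $r\le r_0$.
\item There is a crossing $\Gamma$ in the second direction on which $\wt h_r\le a_0\lambda(r)$ for all $r\le r_0$.
\end{itemize}
Under any coupling, both occur with probability at least~$1/2$. A point $x\in\Gamma\cap\Gamma'$ then satisfies~\eqref{e:meet}, which contradicts Proposition~\ref{p:coup}. Hence $a_\star\ge a_0$.

The same argument applies to $\Theta_f$, now with $|h_r-f(r)|\le a_0\lambda(r)$ on~$\Gamma'$ and $|\wt h_r-f(r)|\le a_0\lambda(r)$ on~$\Gamma$. It shows that almost surely no continuum has $\Theta_f<a_0$.

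A compact set that contains no continuum has topological dimension at most zero. By the sum theorem, so does every countable union of such sets, and every subset of the union is then totally disconnected~\cite[Chapter~II]{HW}. Apply this to the sets~\eqref{e:K} with rational $a'<a_\star$, for both $h$ and~$-h$. This proves Theorem~\ref{t:main}(1) and Corollary~\ref{c:main}. The corresponding sets for $\Theta_f$ with $a'<a_0$ give Theorem~\ref{t:f}. Theorem~\ref{t:main}(2) follows from the definition of~$a_\star$, applied in each rational disc contained in~$D$.
\end{proof}

\section{A coupling of two free fields}\label{s:coup}

This section proves Proposition~\ref{p:coup}. We will choose a large integer $K\ge3$, then a small $a_0>0$, and finally a large integer~$N$. The constants $c,C\in(0,\infty)$ depend on none of these. Put
\[
r_k:=K^{-k},\qquad M:=4a_0\sqrt{\log N}.
\]
All scale indices range over $\{N+1,\dots,2N\}$, and $B(x,r)$ is the open disc.

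\subsection{Multiscale coordinates}

Fix smooth functions $\chi,\psi,\rho,\rho'$ as follows:
\begin{itemize}
\item $\chi$ takes values in $[0,1]$, equals $1$ on $B(0,1)$ and is supported in $B(0,2)$.
\item $\psi$ is supported in $B(0,\frac14)$ and has $\int\psi<0$. It satisfies $\psi(x)\ge0$ for $|x|\ge\frac1{20}$ and $\psi(x)\ge1$ for $\frac1{10}\le|x|\le\frac15$.
\item $\rho$ and $\rho'$ are radial probability densities supported in $B(0,4)\setminus\{0\}$ and $B(0,\frac1{20})\setminus\{0\}$, respectively, and
\begin{equation}\label{e:well}
\rho*\psi(x)\le-c,\qquad|x|\le2 .
\end{equation}
\end{itemize}
To obtain~\eqref{e:well}, take $\rho$ close in $L^1$ to a density that is a positive constant on $B(0,3)$.

A \emph{site} is a pair $i=(k,z)$ with $z\in r_k\Z^2\cap[-\frac32,\frac32]^2$. We write $\chi_i(x):=\chi((x-z)/r_k)$ and $\rho_k(x):=r_k^{-2}\rho(x/r_k)$, and define $\psi_i$ and $\rho_k'$ likewise. Given states $\omega_i=(\xi_i,\zeta_i)\in\R^2$, let
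\[
F_k:=\sum_{i=(k,z)}(\xi_i\chi_i+\zeta_i\psi_i).
\]
We write $F$, $F_{<k}$ and $F_{>k}$ for the sums of $F_j$ over all $j$, over $j<k$ and over $j>k$.

\begin{lemma}\label{l:dec}
There is an absolute constant $\sigma>0$ with the following property. If the $\omega_i$ are independent with law $\mu:=N(0,\sigma^2)^{\otimes2}$, then $Y+F$ is a GFF for some centered Gaussian field $Y$ independent of~$\omega$.
\end{lemma}

\begin{proof}
For deterministic states, let $n_k$ be the $\ell^2$-norm of the coefficients at scale~$k$. The supports at a given scale have bounded overlap. So for $j\le k$,
\[
|\langle\nabla F_j,\nabla F_k\rangle|\le\|\Delta F_j\|_2\|F_k\|_2\le C\,(r_k/r_j)\,n_jn_k .
\]
Hence $\|\nabla F\|_2^2\le C\sum_kn_k^2$. For small~$\sigma$, the covariance operator of~$F$ in $H^1_0(D)$ is therefore at most the identity. Let $Y$ have the complementary covariance.
\end{proof}

For a distribution $v$ and a site $i=(k,z)$, define
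\[
\|v\|_i:=\sup\Bigl\{\bigl|\bigl\langle v,r_k^{-2}g\bigl(\tfrac{\cdot-z}{r_k}\bigr)\bigr\rangle\bigr|\colon g\in C_c^\infty(B(0,10)),\ \|g\|_{H^2}\le1\Bigr\}.
\]
Let $[v]_i$ be the same supremum restricted to $g$ with $\int g=0$. Both are Hilbertian seminorms. For $x,y$ within distance $2r_k$ of~$z$,
\begin{equation}\label{e:norms}
|\rho_k*v(x)|+|\rho'_k*v(x)|\le C\|v\|_i,\qquad
|\rho'_k*v(y)-\rho'_k*v(x)|\le C[v]_i .
\end{equation}

\subsection{Construction of the coupling}

Consider the disjoint sets
\[
S:=[-M,M]^2,\qquad R:=(M,2M]\times[KM,(K+1)M],
\]
and let $p:=\mu(R)$. For large $M$ we have $p\ge e^{-CK^2M^2}$. Let $S_-$ and $S_+$ be the leftmost and the rightmost vertical strips of~$S$ of measure~$p$. For large~$M$ we also have $S_-\subset\{\xi<-M/2\}$.

We define a $\mu$-preserving map $T$ that is the identity off $S\cup R$ and otherwise makes one of three moves:
\begin{itemize}
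\item \emph{Slide:} $T$ maps $S\setminus S_-$ onto $S\setminus S_+$. It keeps $\zeta$ and decreases $\xi$ so that $\mu([-M,\xi]\times[-M,M])$ drops by~$p$. This lowers $\xi$ by at least $\sigma p$.
\item \emph{Dig:} $T$ maps $S_-$ to $R$ in any measure-preserving way.
\item \emph{Fill:} $T$ maps $R$ to $S_+$ in any measure-preserving way.
\end{itemize}

Take $\wt h=Y+\wt F$ as in Lemma~\ref{l:dec}, with states~$\wt\omega_i$. We define new states $\omega_i$ one at a time. We go from $k=2N$ down to $k=N+1$, in a fixed order within each scale. Write $|\cdot|_\infty$ for the maximum norm on~$\R^2$. The site $i=(k,z)$ is \emph{active} if
\begin{equation}\label{e:active}
[Y]_i+\|F_{>k}\|_i+\|\wt F_{>k}\|_i+\sum_{j\le k}2^{j-k}\sum_{w\colon|w-z|\le10r_j}|\wt\omega_{j,w}|_\infty1_{\{\wt\omega_{j,w}\notin S\cup R\}}\le M
\end{equation}
and no earlier site $(k,w)$ with $|w-z|\le10r_k$ has dug or filled. Set $\omega_i:=T(\wt\omega_i)$ if $i$ is active and $\omega_i:=\wt\omega_i$ otherwise. Finally, put $h:=Y+F$.

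\begin{lemma}\label{l:law}
The pairs $(Y,\omega)$ and $(Y,\wt\omega)$ have the same law. In particular, $h$ is a GFF.
\end{lemma}

\begin{proof}
Condition on $Y$, on the set of sites with $\wt\omega_i\notin S\cup R$, and on the states at these sites. These states do not change. The other states are conditionally independent with law $\mu(\,\cdot\,|\,S\cup R)$. Whether a site is active is determined by the conditioning and by the earlier states~$\wt\omega_{i'}$. Since $T$ preserves $\mu(\,\cdot\,|\,S\cup R)$, each new state again has this law given all the earlier ones.
\end{proof}

Next we show that every point is close to many sliding sites. For $x\in[-1,1]^2$, let $z_{2N}$ be a nearest point of $r_{2N}\Z^2$ to~$x$, and let $z_k$ be a nearest point of $r_k\Z^2$ to~$z_{2N}$. Ties are broken by a fixed rule. Then $|x-z_k|<r_k$. Let $X_k(x)$ be the left side of~\eqref{e:active} at $i_k:=(k,z_k)$, with the indicator replaced by~$1$. Call $k$ \emph{good for~$x$} if $X_k(x)\le M/2$.

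If $k$ is good for~$x$, all sites $(k,w)$ with $|w-z_k|\le10r_k$ have $|\wt\omega_{k,w}|_\infty\le M/2$. None of them can dig or fill. Therefore $i_k$ is active and slides.

\begin{lemma}\label{l:good}
With probability tending to one as $N\to\infty$, every $x\in[-1,1]^2$ has at least $N/2$ good scales.
\end{lemma}

\begin{proof}
Fix $x$ and sum each of the four terms of $X_k(x)$ over~$k$. Each sum is a seminorm of a Gaussian field; for the second term this uses Lemma~\ref{l:law}. We claim that each sum has mean at most $CN$ and Lipschitz constant at most $C\sqrt N$ for the Cameron--Martin norm.

The fourth sum is a combination, with bounded coefficients, of at most $CN$ of the variables $|\wt\omega_i|_\infty$. The claim is clear in this case.

For the second and third sums, let $j>k$. Since $H^2\subset L^\infty$, each $\chi_{j,w}$ and $\psi_{j,w}$ has $\|\cdot\|_{i_k}\le CK^{-2(j-k)}$. This seminorm is non-zero for at most $CK^{2(j-k)}$ values of~$w$. Thus
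\[
\E\|F_j\|_{i_k}^2\le CK^{-2(j-k)}\quad\text{and}\quad\|F_j\|_{i_k}\le CK^{-(j-k)}n_j,
\]
with $n_j$ as in the proof of Lemma~\ref{l:dec}. Summing over $j>k$ and over~$k$ gives the claim.

For the first sum, we may replace $Y$ by a GFF, which has larger covariance. By the Poincar\'e inequality, the pairing of a GFF with a rescaled mean-zero test function~$g$ has variance at most $C\|g\|_2^2$. The embedding of $H^2_0(B(0,10))$ in~$L^2$ is Hilbert--Schmidt, and so $\E[h]_i^2\le C$. For $v\in H^1_0(D)$, the $L^1$ Poincar\'e inequality and Cauchy--Schwarz give
\[
[v]_{i_k}^2\le\Bigl(\frac C{r_k}\int_{B_k}|\nabla v|\Bigr)^2\le\frac C{r_k}\int_{B_k}|y-z_{2N}|\,|\nabla v(y)|^2dy,
\]
where $B_k:=B(z_{2N},11r_k)$. Summing a geometric series yields $\sum_k[v]_{i_k}^2\le C\|\nabla v\|_2^2$. This completes the proof of the claim.

Gaussian concentration now gives $\PP(\sum_kX_k(x)>(C+t)N)\le4e^{-ct^2N}$. There are at most $CK^{4N}$ choices of~$z_{2N}$. So for a suitable $t=t(K)$, with probability tending to one, $\sum_kX_k(x)\le(C+t)N$ for all~$x$. Since $M\to\infty$, the lemma follows.
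\end{proof}

\subsection{Proof of Proposition~\ref{p:coup}}

We work on the event of Lemma~\ref{l:good}; the rest of the argument is deterministic. Suppose that $\Gamma$ and~$x$ satisfy~\eqref{e:meet}. Convolution with $\rho_k$ or $\rho'_k$ is a mixture of circle averages. For large~$N$, the radii involved satisfy $r\le r_0$ and $\lambda(r)\le2\sqrt{\log N}$. Hence, for all $k$ and all $y\in\Gamma$,
\begin{equation}\label{e:hyp}
\rho_k*\wt h(y)-\rho_k*h(x)\le M,\qquad\rho'_k*\wt h(y)-\rho'_k*h(x)\le M .
\end{equation}

Write $U_k:=F_k-\wt F_k$, so that $U:=\sum_kU_k$ equals $h-\wt h$. Every move changes $\xi$ by at most $3M$ and $\zeta$ by at most $(K+2)M$. Consequently,
\begin{equation}\label{e:grad}
r_k\|\nabla U_{<k}\|_\infty\le CKM\sum_{j<k}K^{j-k}\le CM .
\end{equation}
Call a site $(k,z)$ \emph{harmful} if it digs and $|x-z|\le2r_k$, or if it fills and $|x-z|\le r_k/20$. A site that is not harmful makes a non-positive contribution to~$U(x)$. Indeed, a slide lowers $\xi$, a fill lowers both $\xi$ and $\zeta$, and $\psi\ge0$ outside $B(0,\frac1{20})$.

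We claim that there is no harmful site if $K$ is large. Otherwise, take a harmful site $i=(k,z)$ with $k$ minimal. Then $U_{<k}(x)\le0$, and so by~\eqref{e:grad},
\begin{equation}\label{e:coarse}
U_{<k}\le CM\quad\text{on }B(z,10r_k).
\end{equation}
Note also that $i$ is active, so~\eqref{e:active} holds.

\smallskip\noindent
\emph{Case 1: $i$ digs.} By the second condition for activity, no other site of scale~$k$ within distance $10r_k$ changes its~$\zeta$. As $\zeta_i-\wt\zeta_i\ge(K-1)M$, the bound~\eqref{e:well} gives
\[
\rho_k*U_k(x)\le CM-c(K-1)M .
\]
By \eqref{e:norms} and~\eqref{e:active}, $|\rho_k*U_{>k}(x)|\le CM$. Together with~\eqref{e:coarse}, this yields $\rho_k*U(x)\le(C-cK)M$. But \eqref{e:hyp} with $y=x$ says that $\rho_k*U(x)\ge-M$. This is impossible for large~$K$.

\smallskip\noindent
\emph{Case 2: $i$ fills.} Since $\Gamma$ is connected and has diameter at least~$r_0$, it contains a point~$y$ with $|y-z|=3r_k/20$. Abbreviate $\bar v:=\rho_k'*v$ and $J:=Y+\wt F_{<k}$. Then
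\begin{multline*}
\rho'_k*\wt h(y)-\rho'_k*h(x)=\bigl(\bar J(y)-\bar J(x)\bigr)-\overline{U_{<k}}(x)\\
+\Bigl(\overline{\wt F_k}(y)-\overline{F_k}(x)\Bigr)+\Bigl(\overline{\wt F_{>k}}(y)-\overline{F_{>k}}(x)\Bigr).
\end{multline*}
States in $S\cup R$ have size at most $(K+1)M$, and the others are controlled by~\eqref{e:active}. As in~\eqref{e:grad}, it follows that $r_k|\nabla\wt F_{<k}|\le CM$ on $B(z,r_k)$. By \eqref{e:norms}, \eqref{e:active} and~\eqref{e:coarse}, the first, second and fourth terms on the right are therefore at least~$-CM$.

For the third term, note that a state outside $S\cup R$ has size larger than~$M$. So \eqref{e:active} forces all states of scale~$k$ within distance $10r_k$ to lie in $S\cup R$. Their $\xi$-coordinates are at most $2M$ in absolute value, both before and after the move. On $B(z,r_k/4)$, the only non-zero $\psi$-profile of scale~$k$ is~$\psi_i$. We have $\wt\zeta_i\ge KM$ and $|\zeta_i|\le M$, and $\psi_i\ge1$ on $B(y,r_k/20)$. So the third term is at least $(K-C)M$. For large~$K$ this contradicts~\eqref{e:hyp}.

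\smallskip
Fix $K$ so that the claim holds. Then $U_k(x)\le0$ for every~$k$, and $U_k(x)\le-\sigma p$ whenever $k$ is good for~$x$. Let $k$ be the largest good scale. No site of this scale near~$x$ digs or fills, so $\rho_k'*U_k(x)\le0$. Using \eqref{e:hyp}, \eqref{e:grad}, \eqref{e:norms} and $X_k(x)\le M/2$, we obtain
\[
-M\le\rho'_k*U(x)\le U_{<k}(x)+CM\le-(N/2-1)\sigma p+CM .
\]
Choose $a_0$ so small that $p\ge e^{-CK^2M^2}\ge N^{-1/2}$. Since $M=O(\sqrt{\log N})$, the last display fails for large~$N$.\qed

\section{Continua inside first passage sets}\label{s:fps}

We now prove Proposition~\ref{p:exist}, assuming Lemmas~\ref{l:dom} and~\ref{l:stab} below.

\subsection{First passage sets}

Consider the square lattice $2^{-n}\Z^2\cap\overline D$. Let $\varphi$ vanish on $\partial D$, and let its values at the interior vertices have density proportional to $\exp\{-\frac12\sum_{vw}(\varphi_v-\varphi_w)^2\}$, the sum being over edges. Extend $\varphi$ to the edges not contained in $\partial D$ by conditionally independent standard Brownian bridges of duration one. This is the metric graph GFF of Lupu~\cite{Lupu}. For $u>0$, let $\A_n$ be the component of $\{\varphi\ge-u\}$ that contains~$\partial D$. We use the following known results.

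\begin{theorem}[Aru, Lupu and Sep\'ulveda~\cite{ALS1,ALS2}]\label{t:ALS}
Let $u>0$.
\begin{enumerate}
\item As $n\to\infty$, the sets $\A_n$ converge in law, for the Hausdorff metric, to a connected compact set $\A\supset\partial D$.
\item The set $\A$ can be coupled with $h$ so that $h=-u+\nu+g$. Here $\nu$ is a non-negative measure and, conditionally on~$\A$, the field $g$ is a GFF in $D\setminus\A$ with zero boundary values.
\item The set $\A_n$ can be coupled so as to contain all paths of a Poisson process of random walk excursions from~$\partial D$. The intensity is an absolute constant times $u^2\sum_eP^e$. The sum is over the edges $e$ from $\partial D$ into~$D$, and $P^e$ is the law of the simple random walk that starts along~$e$ and is stopped upon returning to~$\partial D$.
\end{enumerate}
\end{theorem}

Part (2) is the defining property of the first passage set in~\cite{ALS1}. Parts (1) and~(3) are the convergence theorem and the metric graph isomorphism of~\cite{ALS2}; the latter builds on~\cite{Lupu}.

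\subsection{Bad squares and independent obstacles}

Let $\mathcal Q_k$ be the set of closed dyadic squares of side $2^{-k}$ in $[-1,1]^2$. For $k\ge2$ and $Q\in\mathcal Q_k$, consider the circles with center in~$Q$ and radius in $[2^{-k},2^{1-k}]$. Choose a family $\NN_Q$ of at most $Ck^6$ of them whose parameters form a $2^{-k}k^{-2}$-net. We write $\kappa(v)$ for the average of $v$ over a circle~$\kappa$.

Given $a_1>0$, call $Q$ \emph{bad} if it meets~$\A$ and $|\kappa(g)|>a_1\sqrt{\log k}$ for some $\kappa\in\NN_Q$. Given $2\le k_0\le k_1<\infty$, let $\OO$ be the random family of \emph{obstacles} that contains each $Q\in\mathcal Q_k$ with $k_0\le k\le k_1$ with probability~$k^{-4}$, independently of everything else.

\begin{lemma}\label{l:dom}
There is an absolute constant $a_1$ such that, conditionally on~$\A$, the family of bad squares with $k_0\le k\le k_1$ is stochastically dominated by~$\OO$.
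\end{lemma}

\begin{lemma}\label{l:stab}
There are $u,\delta>0$ and $k_0\ge2$ such that the following holds for every $k_1\ge k_0$. With probability at least~$1/2$, the set $\A\cap[-1,1]^2$ contains a continuum of diameter at least~$\delta$ that avoids the interior of $2Q$ for all $Q\in\OO$.
\end{lemma}

Here and below, $mQ$ is the square concentric with~$Q$ and $m$ times as wide.

\subsection{Proof of Proposition~\ref{p:exist} from Lemmas~\ref{l:dom} and~\ref{l:stab}}

The event in Lemma~\ref{l:stab} is decreasing in~$\OO$. By Lemma~\ref{l:dom}, it still has probability at least~$1/2$ when $\OO$ is replaced by the bad squares with $k_0\le k\le k_1$. These events decrease in~$k_1$. On their intersection, a Hausdorff limit yields a continuum $\Gamma\subset\A\cap[-1,1]^2$ that meets no bad square with $k\ge k_0$.

Approximating circle measures by non-negative test functions, we get from Theorem~\ref{t:ALS}(2) that $\kappa(h)\ge-u+\kappa(g)$ almost surely for each fixed circle. Thus, for $k\ge k_0$,
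\begin{equation}\label{e:net}
\kappa(h)\ge-u-a_1\sqrt{\log k}\quad\text{if }\kappa\in\NN_Q,\ Q\in\mathcal Q_k\text{ and }Q\cap\Gamma\ne\emptyset .
\end{equation}

It remains to pass from the nets to all circles. We use the standard estimate
\[
\operatorname{Var}\bigl(h_r(x)-h_{r'}(x')\bigr)\le C\,\frac{|x-x'|+|r-r'|}{\min\{r,r'\}};
\]
see the proof of~\cite[Proposition~2.1]{HMP}. By Dudley's bound and Gaussian concentration, the probability that $h_r(x)$ oscillates by more than~$1$ over a given cell of the net is at most $Ce^{-ck^2}$. There are at most $C4^kk^6$ cells at scale~$k$. By the Borel--Cantelli lemma, all these oscillations are at most~$1$ for large~$k$. As $\lambda(2^{-k})\sim\sqrt{\log k}$, the bound~\eqref{e:net} gives $\Theta(\Gamma)\le a_1$.\qed

\section{Proofs of the two lemmas}\label{s:tech}

\subsection{Proof of Lemma~\ref{l:dom}}

Condition on~$\A$. Throughout this proof, $Q$ ranges over the squares with $k_0\le k\le k_1$ that meet~$\A$. We first show that, for every choice of one circle $\kappa_Q\in\NN_Q$ per square,
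\begin{equation}\label{e:bessel}
\sum_Q\kappa_Q(v)^2\le C_1\|\nabla v\|_2^2,\qquad v\in H^1_0(D\setminus\A),
\end{equation}
where $C_1$ is absolute. We may assume that $v$ is smooth with compact support. For $\kappa=\partial B(x,r)$, the divergence theorem for the vector field $v(y)^2(y-x)$ gives
\[
\kappa(v)^2\le\kappa(v^2)\le\frac1\pi\int_{B(x,r)}\Bigl(\frac{v^2}{r^2}+\frac{|v||\nabla v|}r\Bigr).
\]
Let $d(y):=\dist(y,\A)$. A point $y$ lies in boundedly many of these discs at each scale, and only at scales with $2^{-k}\ge d(y)/4$. The sum in~\eqref{e:bessel} is thus at most $C\int(v^2/d^2+|v||\nabla v|/d)$. Since $\A$ is connected and contains $\partial D$, the components of $D\setminus\A$ are simply connected. Ancona's Hardy inequality~\cite{An} for such domains states that $\int v^2/d^2\le16\int|\nabla v|^2$. This proves~\eqref{e:bessel}.

Let $e_\kappa\in H^1_0(D\setminus\A)$ represent the functional $v\mapsto\kappa(v)$. We can write $\kappa(g)=\langle e_\kappa,Z\rangle$, where $Z$ is a standard Gaussian vector in the finite-dimensional span of the~$e_\kappa$. Set $\theta:=1/(8C_1)$ and, for $Q\in\mathcal Q_k$,
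\[
\epsilon_Q:=\tfrac12k^{-4},\qquad\Phi_Q(y):=\frac1{|\NN_Q|}\sum_{\kappa\in\NN_Q}e^{\theta\langle e_\kappa,y\rangle^2}.
\]
As in Liggett, Schonmann and Stacey~\cite{LSS}, we add auxiliary randomness before bounding conditional probabilities. Given~$Z$, \emph{mark} each square independently with probability $\min\{1,\epsilon_Q\Phi_Q(Z)\}$. A bad square has $\epsilon_Q\Phi_Q(Z)\ge ck^{\theta a_1^2-10}$. So all bad squares are marked once $a_1$ is large.

Fix a square $Q_0$. Condition on the set $\mathcal M$ of the other marked squares and the set $\mathcal M'$ of the other unmarked ones. The density of~$Z$ is then proportional to
\[
e^{-|y|^2/2}\prod_{Q\in\mathcal M}\Phi_Q(y)\prod_{Q\in\mathcal M}\min\Bigl\{\frac1{\Phi_Q(y)},\epsilon_Q\Bigr\}\prod_{Q\in\mathcal M'}\bigl(1-\epsilon_Q\Phi_Q(y)\bigr)^+ .
\]
Each $\Phi_Q$ is even and log-convex, so the last two products are even and log-concave. Expand the first product as a sum over choices of $(\kappa_Q)$. By~\eqref{e:bessel}, each quadratic form $|y|^2/4-\theta\sum_Q\langle e_{\kappa_Q},y\rangle^2$ is non-negative. The conditional law is therefore a mixture of densities of the form $e^{-|y|^2/4}$ times an even log-concave function.

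By Pr\'ekopa's theorem~\cite{Pr}, every one-dimensional marginal of such a density is $e^{-t^2/4}$ times a non-increasing function of~$|t|$. Its absolute value is thus stochastically dominated by that of an $N(0,2)$ variable. As $\theta|e_\kappa|^2\le1/8$, the conditional mean of $\Phi_{Q_0}(Z)$ is at most~$\sqrt2$. So $Q_0$ is marked with conditional probability at most $2\epsilon_{Q_0}$. Revealing the marks one at a time gives the domination.\qed

\subsection{Proof of Lemma~\ref{l:stab}}

We work on the metric graph, with $n$ sufficiently large in terms of all other parameters. We will repeatedly use one consequence of the invariance principle. For a square annulus of fixed shape, the simple random walk started in its hole traces a circuit around the hole, within the annulus and before leaving the outer square, with probability at least~$c$.

\begin{lemma}\label{l:exc}
Let $Q\subset[-1,1]^2$ be a square of side $2^{-k}$ with $k\ge1$, and let $L>0$. With probability at least $1-e^{-cL^2/k}$, the component of $\partial D$ in $\{\varphi\le L\}$ contains a lattice circuit in $3Q\setminus2Q$ that surrounds~$2Q$. The same holds for $\{\varphi\ge-L\}$.
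\end{lemma}

\begin{proof}
The sum $\sum_eP^e(\text{the walk hits }Q)$ is the effective conductance between $Q$ and~$\partial D$, which is at least $c/k$. After hitting~$Q$, the walk traces the required circuit with probability at least~$c$. Now apply Theorem~\ref{t:ALS}(3) and symmetry.
\end{proof}

We represent the obstacles by raising the level near them. Fix $\ell_0\ge1$, and write $k(Q):=k$ for $Q\in\mathcal Q_k$. For an edge~$e$ and a vertex~$v$, let
\[
\ell_e:=\ell_0+\sum_{Q\in\OO}k(Q)^21_{\{e\subset3Q\}},\qquad\ell(v):=\max_{e\ni v}\ell_e .
\]
Call $e$ \emph{open} if $\varphi>\ell_e$ on all of~$e$, and \emph{closed} otherwise. Given $\OO$ and the vertex values, the edges are independent. By the reflection principle, $e=vw$ is closed with probability
\begin{equation}\label{e:pi}
\pi_e:=\exp\bigl\{-2(\varphi_v-\ell_e)^+(\varphi_w-\ell_e)^+\bigr\}.
\end{equation}

Let $\delta\le1/4$ be a power of two and put $\Lambda_\delta:=[-\delta,\delta]^2$. Let $\mathcal C$ be the set of lattice faces in $\overline D$ that can be reached from outside~$D$ by crossing closed edges only, without entering the interior of~$\Lambda_\delta$. The sides of these faces are the \emph{examined} edges. Their endpoints form a connected set~$V$, which contains all boundary vertices and avoids the interior of~$\Lambda_\delta$. By planar duality, if $V\cap\Lambda_\delta=\emptyset$, then an open circuit surrounds~$\Lambda_\delta$.

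Let $\mathcal G$ be generated by $\OO$, the set of examined edges and their states. Each atom of $\mathcal G$ just specifies $\OO$ and the states of a given set of edges. Conditionally on~$\mathcal G$, the vertex values thus have density proportional to
\begin{equation}\label{e:dens}
\exp\Bigl\{-\frac12\sum_{vw}(\varphi_v-\varphi_w)^2\Bigr\}\prod_{e\text{ examined, closed}}\pi_e\prod_{e\text{ examined, open}}(1-\pi_e).
\end{equation}
The two products depend only on $\varphi|_V$. Given $\mathcal G$ and $\varphi|_V$, the other vertex values therefore form a discrete GFF with these boundary values. We will study
\[
W:=\E\bigl(\varphi_0\,\big|\,\mathcal G,\varphi|_V\bigr),
\]
which is the value at the origin of the harmonic extension of~$\varphi|_V$. Observables of this kind were used for crossing estimates by Ding and Li~\cite{DL} and by Ding, Wirth and Wu~\cite{DWW}. The main point here is that the obstacles do not make~$W$ large.

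\begin{lemma}\label{l:W}
We have $\E W^+\le C\ell_0$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
\emph{Step 1: A killed random walk.} This step adapts an entropic repulsion bound of Schramm and Sheffield~\cite{SS09}. Call the closed examined edges \emph{killing}. Let $X$ be the simple random walk from the origin, killed when it traverses a killing edge or reaches~$\partial D$. Write $P$ for its transition operator and $\mathrm E$ for the expectation over the walk alone. Put $m(v):=\E(\varphi_v^+\,|\,\mathcal G)$, and let $\bar m$ be the discrete harmonic extension of~$m|_V$.

Fix $v\in V\setminus\partial D$. Consider the logarithmic derivative of~\eqref{e:dens} in $t=\varphi_v$, for $t\ge\ell(v)+1$. By~\eqref{e:pi}, a killing edge $e=vw$ contributes
\[
-t+\varphi_w-2(\varphi_w-\ell_e)^+\le-t+\ell_e .
\]
An open examined edge contributes, with $b:=2(\varphi_w-\ell_e)>0$,
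\[
-t+\varphi_w+\frac b{e^{b(t-\ell_e)}-1}\le-t+\varphi_w+1 .
\]
Any other edge contributes $-t+\varphi_w$. The derivative is thus at most $-4(t-t_0)$, where $t_0:=(P\varphi^+)(v)+\ell(v)$. In particular, it is at most $-4$ for $t\ge t_0+1$. So the mean of $\varphi_v^+$, given $\mathcal G$ and all other vertex values, is at most $t_0+2$. It follows that
\[
m(v)\le Pm(v)+\ell(v)+2 .
\]

If $w\notin V$ is adjacent to~$V$, the variance of $\varphi_w$ given $\mathcal G$ and $\varphi|_V$ is the effective resistance from $w$ to~$V$, which is at most~$1$. Hence $m(w)\le\bar m(w)+1$. Off~$V$ we have $\bar m=P\bar m$. Therefore $\bar m\le P\bar m+4\ell1_V$ at all interior vertices, while $\bar m=0$ on~$\partial D$. Iterating, we get
\[
\E(W^+\,|\,\mathcal G)\le\bar m(0)\le4\,\mathrm E\sum_t\ell(X_t)1_V(X_t).
\]
Every face in $\mathcal C$ has a killing side. From any vertex of~$V$, the walk is thus killed within two steps with probability at least $1/16$. So its expected number of visits to~$V$ is bounded, from any starting point. Let $\alpha_Q$ be the probability that $X$ visits $V\cap3Q$. The strong Markov property gives
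\begin{equation}\label{e:alpha}
\E(W^+\,|\,\mathcal G)\le C\ell_0+C\sum_{Q\in\OO}k(Q)^2\alpha_Q .
\end{equation}

\smallskip\noindent
\emph{Step 2: Removing one obstacle.} Let $\beta_Q$ be the probability that the last vertex visited by~$X$ before it is killed lies in~$5Q$. By bounded overlap, $\sum_{Q\in\mathcal Q_k}\beta_Q\le C$ for each~$k$. We use primes for objects defined from the same field~$\varphi$ and the obstacles $\OO\setminus\{Q\}$. We claim that
\begin{equation}\label{e:ab}
\alpha_Q\le C\beta_Q' .
\end{equation}

If $V'\cap3Q=\emptyset$, adding $Q$ changes the level of no examined edge. Then $V=V'$ and $\alpha_Q=0$. Otherwise, there is a path of faces from outside~$D$ to a face in~$4Q$ that crosses only edges which kill~$X'$. Every circuit around $4Q$ uses one of these edges. So once $X'$ is in~$3Q$, it is killed inside $5Q$ with probability at least~$c$. Moreover, raising levels can only close edges and enlarge~$\mathcal C$, so every edge that kills $X'$ also kills~$X$. Hence $X'$ reaches $3Q$ with probability at least~$\alpha_Q$. This proves~\eqref{e:ab}.

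The variable $\beta'_Q$ is independent of the event $\{Q\in\OO\}$ and equals $\beta_Q$ on its complement. For $Q\in\mathcal Q_k$ we conclude that
\[
\E\bigl(\alpha_Q1_{\{Q\in\OO\}}\bigr)\le Ck^{-4}\,\E\beta'_Q\le2Ck^{-4}\,\E\beta_Q .
\]
The sum in~\eqref{e:alpha} thus has mean at most $C\sum_kk^{-2}$.
\end{proof}

From this one-sided bound we get an estimate of ballot type:

\begin{lemma}\label{l:reach}
For small $\delta$ we have $\PP(V\cap\Lambda_\delta\ne\emptyset)\le C\ell_0^{2/3}(\log(1/\delta))^{-1/3}$.
\end{lemma}

\begin{proof}
Let $G_A$ be the variance at the origin of the discrete GFF that vanishes outside~$A$. It is a quarter of the expected number of visits to the origin by the simple random walk from the origin before it leaves~$A$. Let $\Lambda^\circ$ be the interior of~$\Lambda_\delta$, and put
\[
\tau:=G_D-G_{\Lambda^\circ}\ge c\log(1/\delta).
\]
The conditional mean of $\varphi_0$ given $\OO$ and the field outside $\Lambda^\circ$ has law $N(0,\tau)$. Since $W$ is a further conditional expectation of this variable,
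\[
\E W=0,\qquad\E W^4\le3\tau^2,\qquad\E W^2=\E(G_D-G_{D\setminus V}).
\]

Suppose that $V$ meets $\Lambda_\delta$, so that it connects $\partial\Lambda_\delta$ to~$\partial D$. Consider the simple random walk between its first visits to $\partial\Lambda_{2^j\delta}$ and $\partial\Lambda_{2^{j+1}\delta}$, for $j\ge0$. During this time, its expected number of visits to the origin is at most~$C$. If it has not yet hit~$V$, it does so during this time with probability at least~$c$. Summing over~$j$ gives $G_{D\setminus V}\le G_{\Lambda^\circ}+C$.

By H\"older's inequality, $\E|W|=2\E W^+$ and Lemma~\ref{l:W},
\[
(\tau-C)\,\PP(V\cap\Lambda_\delta\ne\emptyset)\le\E W^2\le(\E|W|)^{2/3}(\E W^4)^{1/3}\le C(\ell_0\tau)^{2/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:stab}]
We choose $\ell_0$, $\delta$, $k_0$ and $u$, in this order, so that each of the following events has probability at least $9/10$ for every $k_1$ and all large~$n$:
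\begin{enumerate}
\item The component of $\partial D$ in $\{\varphi\le\ell_0\}$ contains a circuit in $[-1,1]^2$ around the origin. Here we use Lemma~\ref{l:exc} with $Q=[-\frac14,\frac14]^2$.
\item An open circuit $\Gamma$ surrounds $\Lambda_\delta$. Here we use Lemma~\ref{l:reach}, whose bound does not depend on $k_0$ or~$k_1$.
\item For all $k_0\le k\le k_1$ and all $Q\in\mathcal Q_k$, there is a circuit in $3Q\setminus2Q$ around $2Q$ on which $\varphi\le k^2$. By Lemma~\ref{l:exc}, this fails with probability at most $\sum_{k\ge k_0}4^{k+1}e^{-ck^3}$. We also require $2^{-k_0}<\delta/10$.
\item The set $\A_n$ meets $\Lambda_\delta$. Here we use Lemma~\ref{l:exc} with $L=u$ and a square such that $3Q\subset\Lambda_\delta$.
\end{enumerate}

Suppose that all four events occur. Since $\varphi>\ell_0$ on~$\Gamma$, the component in~(1) lies outside~$\Gamma$, and so $\Gamma\subset[-1,1]^2$. By~(4), the set $\A_n$ meets~$\Gamma$ and hence contains it. If $\Gamma$ met $2Q$ for some $Q\in\OO$, it would reach the circuit in~(3) along an edge contained in~$3Q$. This is impossible, because $\varphi>k(Q)^2$ on every open edge in~$3Q$.

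Thus, with probability at least~$1/2$, the conclusion of the lemma holds with $\A_n$ in place of~$\A$. For each of the finitely many values of~$\OO$, the compact sets that satisfy this conclusion form a closed family for the Hausdorff metric. Theorem~\ref{t:ALS}(1) and the Portmanteau theorem transfer the bound to~$\A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991).

\bibitem{An} A.~Ancona. On strong barriers and an inequality of Hardy for domains in $\R^n$. \emph{J. London Math. Soc.} 34 (1986).

\bibitem{ALS1} J.~Aru, T.~Lupu and A.~Sep\'ulveda. First passage sets of the 2D continuum Gaussian free field. \emph{Probab. Theory Related Fields} 176 (2020).

\bibitem{ALS2} J.~Aru, T.~Lupu and A.~Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Comm. Math. Phys.} 375 (2020).

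\bibitem{APP} J.~Aru, L.~Papon and E.~Powell. Thick points of the planar GFF are totally disconnected for all $\gamma\ne0$. \emph{Electron. J. Probab.} 28 (2023). arXiv:2209.04247.

\bibitem{DGZ} J.~Ding, E.~Gwynne and Z.~Zhuang. Percolation of thick points of the log-correlated Gaussian field in high dimensions. Preprint.

\bibitem{DL} J.~Ding and L.~Li. Chemical distances for percolation of planar Gaussian free fields and critical random walk loop soups. \emph{Comm. Math. Phys.} 360 (2018).

\bibitem{DWW} J.~Ding, M.~Wirth and H.~Wu. Crossing estimates from metric graph and discrete GFF. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022).

\bibitem{HMP} X.~Hu, J.~Miller and Y.~Peres. Thick points of the Gaussian free field. \emph{Ann. Probab.} 38 (2010).

\bibitem{HW} W.~Hurewicz and H.~Wallman. \emph{Dimension Theory.} Princeton University Press, 1941.

\bibitem{LSS} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997).

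\bibitem{Lupu} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016).

\bibitem{Pr} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34 (1973).

\bibitem{SS09} O.~Schramm and S.~Sheffield. Contour lines of the two-dimensional discrete Gaussian free field. \emph{Acta Math.} 202 (2009).

\bibitem{SS13} O.~Schramm and S.~Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).

\bibitem{Sh} S.~Sheffield. Gaussian free fields for mathematicians. \emph{Probab. Theory Related Fields} 139 (2007). arXiv:math/0312099.

\end{thebibliography}

\end{document}
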